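\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Lipschitz interfaces with arbitrary boundary conditions]{Logarithmic fluctuations and local equilibrium for Lipschitz interfaces: The case of arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take an integer valued interface on $\bbZ^d$, $d\ge2$, with bounded increments and any periodic convex interaction. We prove that in every domain without holes, and for every boundary condition, the variance of the height is at most a constant times the logarithm of the distance to the boundary. The constant does not depend on the temperature. For planar translation invariant models we also prove that the local statistics are those of an ergodic tilted state wherever the variance diverges, that every rough extremal gradient Gibbs measure is translation invariant, and that the logarithmic bound holds in the tilted state of every slope.
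\end{abstract}
\maketitle

\section{Introduction}

Fix integers $d\ge2$ and $M,p\ge1$. To each bond $e=(x,x+e_i)$ of $\bbZ^d$ attach a convex function $V_e:\bbZ\to\bbR\cup\{+\infty\}$ which is finite exactly on a non-empty interval contained in $[-M,M]$. We assume that the family $\{V_e\}$ is invariant under translations by $p\bbZ^d$. No other symmetry is required, and the temperature is absorbed into the $V_e$. A function $h:\bbZ^d\to\bbZ$ is \emph{admissible} if $V_e(\nabla_eh)<\infty$ for all $e$, where $\nabla_eh=h(x+e_i)-h(x)$. A \emph{domain} is a finite set $\Lambda\subset\bbZ^d$ with connected complement. Given a domain and an admissible $b$, the finite volume Gibbs measure is
\[
\mu_\Lambda^b(h)=\frac1{Z_\Lambda^b}\exp\Big\{-\sum_{e\cap\Lambda\ne\emptyset}V_e(\nabla_eh)\Big\},\qquad h=b\ \text{ on }\Lambda^c .
\]
Examples are uniform $M$-Lipschitz functions, the solid-on-solid and discrete Gaussian models with truncated increments, square ice and domino tilings. We write $m(x)=m_\Lambda^b(x)$ and $v(x)=v_\Lambda^b(x)$ for the mean and the variance of $h(x)$. Distances are taken in the $\ell^1$ norm.

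Our main result says that no boundary condition makes the interface fluctuate on a larger scale than a planar free field.

\begin{Th}\label{main}
There is a constant $C=C(d,M,p)$ with the following property. For every domain $\Lambda$, every admissible $b$ and every $x\in\Lambda$,
\begin{equation}\label{varbound}
v_\Lambda^b(x)\le C\,\ell(x),\qquad \ell(x)=\log\big(2+\dist(x,\Lambda^c)\big).
\end{equation}
Moreover, for all $t\ge0$,
\begin{equation}\label{tail}
\mu_\Lambda^b\big(|h(x)-m(x)|\ge t\big)\le2\exp\Big\{-\frac{t^2}{C\,(t+\ell(x))}\Big\}.
\end{equation}
\end{Th}

By a union bound, $\max_x|h(x)-m(x)|\le C'\log(2+|\Lambda|)$ with probability at least $1-1/|\Lambda|$. In $d=2$ the order in \eqref{varbound} is attained, for instance by square ice with flat boundary values \cite{DHLRR}.

The remaining results concern $d=2$ and $p=1$. Let $U$ be the open rectangle of slopes $u$ such that $u_i$ lies strictly between the extreme increments allowed in direction $i$. By Sheffield's theorem, which we recall in Subsection~\ref{sub_states}, each $u\in U$ carries a unique ergodic gradient Gibbs measure $\mu_u$. We call it the \emph{tilted state} of slope $u$.

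\begin{Th}\label{local}
Let $d=2$ and $p=1$.
\begin{enumerate}
\item[(i)] Let $(\Lambda_N,b_N)$ be any sequence of domains and boundary conditions such that $v_{\Lambda_N}^{b_N}(0)\to\infty$ and such that the mean gradient at the origin converges to some $u\in U$. Then the law of $\nabla h$ under $\mu_{\Lambda_N}^{b_N}$ converges locally to $\mu_u$.
\item[(ii)] Every extremal gradient Gibbs measure is either the gradient of a Gibbs measure on heights, or one of the tilted states $\mu_u$, $u\in U$.
\end{enumerate}
\end{Th}

Translation invariance is a conclusion in both parts, not an assumption. The variance hypothesis in (i) is also necessary when $u\notin\bbZ^2$ and $\dist(0,\Lambda_N^c)\to\infty$.

Say that $F$ is \emph{$r$-local} if it depends only on the increments of $h$ along bonds inside the ball of radius $r$ around the origin. Let $\|F\|$ be its supremum norm, and put $\tau_xh=h(x+\cdot)$.

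\begin{Th}\label{tilted}
Let $d=2$ and $p=1$. There are positive constants $C,c$, depending only on $M$, such that for every $u\in U$ the function $G(x)=\Var_{\mu_u}(h(x)-h(0))$ satisfies
\begin{equation}\label{Gbound}
G(x)\le C\log(2+|x|),
\end{equation}
and, for all $r$-local $F$ and $F'$,
\begin{equation}\label{covbound}
\big|\Cov_{\mu_u}(F,F'\circ\tau_x)\big|\le4^{r+1}\|F\|\,\|F'\|\,e^{-c\,G(x)} .
\end{equation}
\end{Th}

The motivation comes from the paper of Caputo and Ioffe \cite{CI}. For a harmonic interface with bond disorder they classified the tilted states and recovered them from finite volume. They did so with a view to the conjecture of \cite{GOS} that fluctuations in the Funaki--Spohn states \cite{FS} are those of a free field determined by the Hessian of the surface tension. For real valued heights and uniformly convex potentials this is now a theorem \cite{AW}. For integer heights the random walk representation behind these works is missing. Free field limits are known in solvable cases \cite{KOS,DKLM} and in perturbative regimes, see for example \cite{GMT,BPR,LL}. We do \emph{not} prove the Hessian identity for integer heights. We prove the upper bound on fluctuations which it predicts, up to a constant, together with the local approximation by tilted states. Both hold at all temperatures and slopes.

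To our knowledge, the best earlier bound at the generality of Theorem~\ref{main} is $v(x)\le C\dist(x,\Lambda^c)$, which follows from the martingale argument of Cohn, Elkies and Propp \cite{CEP}. Logarithmic bounds were obtained from exact solutions \cite{KOS}, from the perturbative analyses just cited, or, for particular models with flat boundary values, from crossing estimates \cite{DHLRR,GM}. For lozenge tilings of polygons, Huang \cite{Hu} bounded the fluctuations by an arbitrarily small power of the diameter. Theorem~\ref{local} is related to the local statistics conjecture of Cohn, Kenyon and Propp \cite{CKP}, proved for lozenge tilings by Aggarwal \cite{Ag}. His result is stronger for that model. We assume that the variance diverges, and we identify the slope as the mean gradient rather than as the gradient of the limit shape.

The proof of Theorem~\ref{main} rests on a difference inequality of Liouville type. We construct a function $W$, comparable to $v$, such that
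\begin{equation}\label{liouville}
|W(x+z)-2W(x)+W(x-z)|\le C e^{-W(x)},\qquad z=pe_1,\dots,pe_d .
\end{equation}
Since $W$ vanishes outside $\Lambda$, this forces $e^{W/2}$ to be Lipschitz. The reason for \eqref{liouville} is that the interface and its translate by $z$ have boundary values at bounded distance. Two such interfaces can be exchanged near $x$, except on an event of probability exponentially small in $v(x)$.

The exchange is a form of Sheffield's cluster swapping \cite{Sh}, or of the reflection transformation studied in \cite{CP}. The resulting sum of independent signs is modelled on the loop picture for two dimer configurations. Comparison of a height function with its translate was used in \cite{CPST}. Passing from a zero-free region to cumulant bounds through a positive harmonic function is an idea of Michelen and Sahasrabudhe \cite{MS}.

Section~\ref{sec_replicas} decomposes the difference of two interfaces into nested reflections. Section~\ref{sec_mgf} derives bounds on moment generating functions and covariances. Theorem~\ref{main} is proved in Section~\ref{sec_main}, and Theorems~\ref{local} and~\ref{tilted} in Section~\ref{sec_states}. Two elementary lemmas are proved in the Appendix.

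\section{Two replicas in finite volume}\label{sec_replicas}

Throughout the paper
\begin{equation}\label{constants}
L=2pM,\quad K=4L,\quad R=\frac\pi{2K},\quad\theta_0=\frac{2R}3,\quad\lambda_0=\frac R{12},\quad\kappa=\frac{R^2}{72}.
\end{equation}
In particular $\cos(K\theta_0)=1/2$.

\subsection{Nested reflections}\label{sub_nested}
We begin with a combinatorial statement. Consider a connected, locally finite graph with vertex set $\bbV$, multiple bonds being allowed, such that
\begin{equation}\label{cycles}
\text{every cycle is a sum modulo $2$ of closed walks of length at most $4$.}
\end{equation}
Let $\Gamma\subset\bbV$ be non-empty and connected, with $A_0=\bbV\setminus\Gamma$ finite, and let $o\in A_0$. Fix numbers $\xi_e\in[0,L]$. Let $\cD$ be the set of functions $D:\bbV\to\bbZ$ which have a prescribed parity at each vertex, take prescribed values in $[-L,L]$ on $\Gamma$, and satisfy $|\nabla_eD|\le\xi_e$ for all $e$. We assume $\cD\neq\emptyset$.

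A \emph{boundary bond} of a set $A$ has exactly one endpoint in $A$. The set of both endpoints of all boundary bonds is denoted $\partial A$. Call $A$ \emph{simple} if $o\in A\subset A_0$ and both $A$ and $\bbV\setminus A$ are connected. If $o\in A\subset A_0$ and $A$ is connected, its \emph{filling} is the complement of the component of $\bbV\setminus A$ containing $\Gamma$. The filling is simple, and its boundary bonds are boundary bonds of $A$. It is contained in every subset of $A_0$ which contains $A$ and has connected complement.

Given $D\in\cD$ and $k\in\bbZ$, a bond $e=\{x,y\}$ is \emph{$k$-closed} if
\[
|D(x)-k|+|D(y)-k|\le\xi_e .
\]
This holds in particular when $k$ lies between $D(x)$ and $D(y)$. A \emph{$k$-set} is a simple set all of whose boundary bonds are $k$-closed. If $A$ is a $k$-set, then $|D-k|\le L$ on $\partial A$, and replacing $D$ by $2k-D$ on $A$ gives another element of $\cD$.

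\begin{Le}\label{nested}
The filling of the union of two $k$-sets is a $k$-set. If $A$ is a $k$-set and $A'$ is a $(k\pm2K)$-set, then one of them strictly contains the other.
\end{Le}
\begin{proof}
The first claim follows from the properties of the filling. For the second, note that $\partial A$ and $\partial A'$ are at distance greater than $2$, since otherwise $2K\le L+2L+L$. By Lemma~\ref{timar}, $\partial A'$ can be traversed in steps of length at most $2$. Hence it lies entirely in $A$ or entirely in $\bbV\setminus A$. In the first case the connected set $\bbV\setminus A$ contains $\Gamma$ and avoids $\partial A'$, so $A'\subset A$. In the second case the connected set $A$ contains $o$ and avoids $\partial A'$, so $A\subset A'$. The inclusions are strict because the boundaries are disjoint.
\end{proof}

Put $k_0=0$, and note that $|D-k_0|\le2L$ on $\partial A_0$. Given $A_j$ and $k_j$, let $\cA_{j+1}$ be the family of all $(k_j+K)$-sets and $(k_j-K)$-sets contained in $A_j$. If this family is empty, stop and put $n=j$. Otherwise it has a largest element $A_{j+1}$, by Lemma~\ref{nested}. We denote its level by $k_{j+1}=k_j+\varepsilon_{j+1}K$, where $\varepsilon_{j+1}=\pm1$.

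For $A\in\cA_{j+1}$ we have $|D-k_j|\ge3L$ on $\partial A$, whereas $|D-k_j|\le2L$ on $\partial A_j$. Therefore $\partial A\cap\partial A_j=\emptyset$, and consequently
\begin{equation}\label{inside}
A\cup\partial A\subset A_j\setminus\partial A_j\qquad\text{for all }A\in\cA_{j+1}.
\end{equation}
So the construction stops, and no bond is a boundary bond of two different sets $A_j$. We obtain
\[
D(o)=K(\varepsilon_1+\dots+\varepsilon_n)+\rho,\qquad\rho=D(o)-k_n .
\]
Here $|\rho|<K$. Indeed, if $\rho\ge K$, the component of $o$ in $\{D\ge k_n+K\}$ avoids $\partial A_n$, and its filling belongs to $\cA_{n+1}$. The case $\rho\le-K$ is symmetric.

For $1\le j\le n$, let $T_jD$ equal $2k_j-D$ on $A_j$, and $D$ elsewhere.

\begin{Le}\label{flip}
The map $T_j$ preserves $n$, the sets $A_1,\dots,A_n$ and the signs $\varepsilon_1,\dots,\varepsilon_j$. It reverses $\varepsilon_{j+1},\dots,\varepsilon_n$ and $\rho$. In particular it is an involution of $\{D\in\cD:n\ge j\}$.
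\end{Le}
\begin{proof}
Write $\tilde D=T_jD$. Let $i\le j$, and suppose that the first $i-1$ steps of the construction agree for $D$ and $\tilde D$. The set $A_i$ is a $k_i$-set for $\tilde D$. For $i<j$ this follows from \eqref{inside}, and for $i=j$ it holds because $T_j$ does not change $|D-k_j|$. Thus the set $\tilde A$ selected for $\tilde D$ at step $i$ contains $A_i$. Let $\tilde k=k_{i-1}\pm K$ be its level.

Take a boundary bond of $\tilde A$. If it has no endpoint in $A_j$, it is $\tilde k$-closed for $D$ as well. Otherwise it is a boundary bond of both $A_i$ and $A_j$, so $i=j$. It is then both $k_j$-closed and $\tilde k$-closed for $\tilde D$, which forces $\tilde k=k_j$. Again it is $\tilde k$-closed for $D$. Hence $\tilde A$ belongs to the family $\cA_i$ of $D$, so $\tilde A=A_i$ and $\tilde k=k_i$.

By \eqref{inside}, the steps after the $j$-th use only the values on $A_j$. There $\tilde D$ is the mirror image of $D$ about $k_j$.
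\end{proof}

\begin{Pro}\label{signs}
Let $D$ be uniformly distributed on $\cD$. Then for every real $\theta$,
\begin{equation}\label{cosine}
\bbE\cos(\theta D(o))=\bbE\big[\cos^n(K\theta)\cos(\rho\theta)\big].
\end{equation}
Consequently, for every integer $r\ge0$,
\begin{equation}\label{fewsets}
\bbP(n\le r)\le2^{r+1}\,\bbE\cos(\theta_0D(o)).
\end{equation}
\end{Pro}
\begin{proof}
On $\{n=0\}$ we have $D(o)=\rho$. On $\{n\ge1\}$, the map $T_n$ reverses only $\rho$, and $T_jT_{j+1}$ reverses only $\varepsilon_{j+1}$ for $1\le j<n$. These maps preserve the uniform measure. So, given $n$, $\varepsilon_1$ and $|\rho|$, the variables $\varepsilon_2,\dots,\varepsilon_n,\rho$ are independent and symmetric. This gives \eqref{cosine}. At $\theta=\theta_0$ the integrand on the right is at least $2^{-n-1}$, which gives \eqref{fewsets}.
\end{proof}

\subsection{The conditional law of the difference}\label{sub_pairs}
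For two interfaces $h,h'$ put $S=h+h'$ and $D=h-h'$. If $\nabla_eS=s$, the joint weight of the bond $e$, as a function of $\eta=\nabla_eD\in s+2\bbZ$, is
\[
w_{e,s}(\eta)=\exp\Big\{-V_e\Big(\frac{s+\eta}2\Big)-V_e\Big(\frac{s-\eta}2\Big)\Big\}.
\]
This function is even, is non-increasing in $|\eta|$ by convexity, and vanishes for $|\eta|>2M$. Hence
\[
w_{e,s}(\eta)=\sum_{\xi\in s+2\bbZ,\ 0\le\xi\le2M}\big(w_{e,s}(\xi)-w_{e,s}(\xi+2)\big)\,\mathbf 1_{\{|\eta|\le\xi\}}
\]
with non-negative coefficients. We regard the summation indices $\xi_e$ as additional random variables. Given $S$ and $\xi$, the difference $D$ is then uniform among the functions which have the parity of $S$, have the right boundary values, and satisfy $|\nabla_eD|\le\xi_e$. This remains true if the law of the pair is tilted by any function of $S$. We use it in two ways.

\smallskip
\noindent\emph{(A) Two boundary conditions.} Let $h$ and $h'$ be independent, with laws $\mu_\Lambda^b$ and $\mu_{\Lambda'}^{b'}$ tilted by $e^{\lambda h(o)}$ and $e^{\lambda h'(o)}$, where $o\in\Lambda\cap\Lambda'$. The set $\Gamma=\Lambda^c\cup(\Lambda')^c$ is connected. Suppose that $|D|\le L$ on $\Gamma$ almost surely. Condition on $S$, on the values of $D$ on $\Gamma$, and on $\xi_e$ for the bonds not contained in $\Gamma$. Put $\xi_e=L$ on the other bonds. We are then in the setting of Subsection~\ref{sub_nested} on the graph $\bbZ^d$, whose cycles are generated by the unit squares.

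\smallskip
\noindent\emph{(B) Two points.} Let $h$ and $h'$ be independent, each with law $\mu_\Lambda^b$ tilted by $e^{\lambda X}$, where $X=h(x)-h(y)$. Contract $\Lambda^c$, on which $D=0$, to a single vertex. Since $\Lambda^c$ is connected, each cycle of the contracted graph is the image of a cycle of $\bbZ^d$. Hence \eqref{cycles} holds. If $x$ and $y$ are the same vertex of this graph, then $X$ is constant, and all statements about it below are trivial. Otherwise take $\Gamma=\{y\}$ and $o=x$. Given $S$ and $\xi$, the function $D-D(y)$ is uniform on a set of the form $\cD$. Its value at $o$ is $X-X'$, where $X'=h'(x)-h'(y)$.

\smallskip
In both cases $T_j$ keeps $S$ fixed and reverses $\nabla D$ on the bonds inside $A_j$. So it \emph{exchanges the increments of $h$ and $h'$ inside $A_j$}, and it leaves them unchanged on the bonds outside $A_j$.

\section{Moment generating functions and covariances}\label{sec_mgf}

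In this section $X=h(x)-h(y)$ is distributed according to $\mu_\Lambda^b$, and $\sigma^2$ is its variance. We write $\bbE_\lambda$ for the expectation tilted by $e^{\lambda X}$. The choice $y\notin\Lambda$ covers the case of a single height.

\subsection{Bounds in a strip}
\begin{Pro}\label{strip}
Let $\Phi(\lambda)=\log\bbE e^{\lambda X}$. For real $|\lambda|\le\lambda_0$,
\begin{equation}\label{harnack}
\tfrac12\sigma^2\le\Phi''(\lambda)\le\tfrac32\sigma^2,\qquad\big|\bbE_\lambda e^{i\theta_0X}\big|\le e^{-\kappa\sigma^2}.
\end{equation}
\end{Pro}
\begin{proof}
By (B) and \eqref{cosine}, for all real $\lambda$ and $\theta$,
\[
\big|\bbE_\lambda e^{i\theta X}\big|^2=\bbE\big[\cos^n(K\theta)\cos(\rho\theta)\big],
\]
where the law of $(n,\rho)$ depends on $\lambda$ but not on $\theta$. Since $|\rho|<K$, the right side is positive and non-increasing on $[0,R)$. Thus $\Phi$ extends holomorphically to the strip $|\operatorname{Im}\zeta|<R$, and
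\begin{equation}\label{positive}
\operatorname{Im}\Phi'(\lambda+i\theta)=-\partial_\theta\operatorname{Re}\Phi(\lambda+i\theta)\ge0,\qquad0\le\theta<R .
\end{equation}
Expand $\Phi'(\lambda+\zeta)=\sum_{j\ge0}a_j\zeta^j$. The coefficients are real, and $a_1=\Phi''(\lambda)$. For $j\ge1$ and $s<R$,
\[
a_js^j=\frac2\pi\int_0^\pi\operatorname{Im}\Phi'(\lambda+se^{i\alpha})\sin(j\alpha)\,d\alpha .
\]
Now use \eqref{positive} and $|\sin j\alpha|\le j\sin\alpha$, and let $s\uparrow R$. This gives the classical coefficient bound for typically real functions,
\begin{equation}\label{coeff}
|a_j|\le j\,\Phi''(\lambda)\,R^{1-j}.
\end{equation}
Expanding at $0$, we find for $|\lambda|\le\lambda_0$ that
\[
|\Phi''(\lambda)-\sigma^2|\le\sigma^2\sum_{j\ge2}j^2\,12^{1-j}\le\tfrac12\sigma^2 .
\]
Expanding at $\lambda$, we find for $0\le\theta\le R/3$ that
\[
\operatorname{Im}\Phi'(\lambda+i\theta)\ge\theta\,\Phi''(\lambda)\Big(1-\sum_{j=3,5,\dots}j\,3^{1-j}\Big)\ge\tfrac12\,\theta\,\Phi''(\lambda).
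\]
Integrate over $[0,R/3]$, and use \eqref{positive} on $[R/3,\theta_0]$. We obtain
\[
-\log\big|\bbE_\lambda e^{i\theta_0X}\big|\ge\frac{R^2}{36}\,\Phi''(\lambda)\ge\kappa\sigma^2 .\qedhere
\]
\end{proof}

\subsection{Decay of correlations}
\begin{Pro}\label{decay}
If $F$ and $F'$ are $r$-local, then
\begin{equation}\label{finitecov}
\big|\Cov_{\mu_\Lambda^b}(F\circ\tau_x,F'\circ\tau_y)\big|\le4^{r+1}\|F\|\,\|F'\|\,e^{-2\kappa\sigma^2}.
\end{equation}
\end{Pro}
\begin{proof}
Use (B) with $\lambda=0$. The covariance equals
\[
\tfrac12\,\bbE\big[\big(F(\tau_xh)-F(\tau_xh')\big)\big(F'(\tau_yh)-F'(\tau_yh')\big)\big].
\]
Suppose that $n\ge2r+1$. A path from $y$ into $A_{r+1}$ crosses the boundaries of $A_1,\dots,A_{r+1}$. A path from $x$ out of $A_{r+1}$ crosses those of $A_{r+1},\dots,A_n$. Each therefore has more than $r$ bonds. So $A_{r+1}$ contains the ball of radius $r$ around $x$ and misses the one around $y$. Then $T_{r+1}$ reverses the first factor and preserves the second, and the event $\{n\ge2r+1\}$ contributes zero. By \eqref{fewsets} and \eqref{harnack}, its complement has probability at most $2^{2r+1}|\bbE e^{i\theta_0X}|^2\le2^{2r+1}e^{-2\kappa\sigma^2}$.
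\end{proof}

\section{The fluctuation bound}\label{sec_main}

Fix $\Lambda$ and $b$. Let $\mu_{x,\lambda}$ be the measure $\mu_\Lambda^b$ tilted by $e^{\lambda h(x)}$. A \emph{step} is one of the vectors $\pm pe_i$.

\subsection{Moving the point of observation}
The next estimate is where periodicity is used.

\begin{Pro}\label{shift}
For every $x\in\bbZ^d$, every step $z$, every $|\lambda|\le\lambda_0$ and every $r$-local $F$,
\begin{equation}\label{shiftbound}
\big|\mu_{x+z,\lambda}(F\circ\tau_{x+z})-\mu_{x,\lambda}(F\circ\tau_x)\big|\le2^{r+2}\|F\|\,e^{-\kappa v(x)} .
\end{equation}
\end{Pro}
\begin{proof}
If $x$ or $x+z$ lies outside $\Lambda$, then $v(x)\le(pM)^2$. In that case $e^{-\kappa v(x)}\ge1/2$, and there is nothing to prove.

Otherwise, let $h$ and $g$ be independent with laws $\mu_{x,\lambda}$ and $\mu_{x+z,\lambda}$, and put $h'=\tau_zg$. By periodicity, $h'$ has the law $\mu_{\Lambda-z}^{\tau_zb}$ tilted by $e^{\lambda h'(x)}$. If $y\notin\Lambda$, then $h(y)=g(y)$, so
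\[
|D(y)|=|g(y)-g(y+z)|\le pM .
\]
If $y+z\notin\Lambda$, then $g(y+z)=h(y+z)$, and again $|D(y)|\le pM$. Thus (A) applies with $o=x$.

The left side of \eqref{shiftbound} equals $|\bbE[F(\tau_xh)-F(\tau_xh')]|$. If $n>r$, every path from $x$ out of $A_1$ has more than $r$ bonds. Then $T_1$ exchanges the two terms, so this event contributes zero. Finally, \eqref{fewsets}, the independence of $h$ and $h'$, and \eqref{harnack} give
\[
\bbP(n\le r)\le2^{r+1}\operatorname{Re}\big(\bbE e^{i\theta_0h(x)}\,\bbE e^{-i\theta_0h'(x)}\big)\le2^{r+1}e^{-\kappa v(x)} .\qedhere
\]
\end{proof}

\subsection{An inequality of Liouville type}
Define
\[
W(x)=\log\mu_\Lambda^b\big(e^{\lambda_0h(x)}\big)+\log\mu_\Lambda^b\big(e^{-\lambda_0h(x)}\big).
\]
This function vanishes outside $\Lambda$. By Taylor's formula and \eqref{harnack},
\begin{equation}\label{Wv}
\tfrac12\lambda_0^2\,v(x)\le W(x)\le\tfrac32\lambda_0^2\,v(x)\le\kappa\,v(x).
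\end{equation}
We work with $W$ rather than $v$ because its increments are expressed through local observables.

\begin{Pro}\label{prop_liouville}
For every $x\in\bbZ^d$ and every step $z$,
\begin{equation}\label{secondW}
|W(x+z)-2W(x)+W(x-z)|\le2^{p+5}e^{-W(x)} .
\end{equation}
Consequently, for a constant $C_2=C_2(p)$,
\begin{equation}\label{lipschitz}
\big|e^{W(x+z)/2}-e^{W(x)/2}\big|\le C_2 .
\end{equation}
\end{Pro}
\begin{proof}
For $\lambda=\pm\lambda_0$ put $F_\lambda(h)=e^{\lambda(h(z)-h(0))}$. This function is $p$-local and takes values in $[1/2,2]$. We have
\[
W(x+z)-W(x)=\sum_{\lambda=\pm\lambda_0}\log\mu_{x,\lambda}(F_\lambda\circ\tau_x).
\]
Subtract the same identity at $x-z$, and apply Proposition~\ref{shift} at $x$ with the step $-z$. Since the logarithm is $2$-Lipschitz on $[1/2,2]$, the result is at most $2^{p+5}e^{-\kappa v(x)}$ in absolute value. By \eqref{Wv} this proves \eqref{secondW}.

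The sequence $f(j)=W(x+jz)$ therefore satisfies the hypothesis of Lemma~\ref{ode} with $\gamma=1/2$. It vanishes for large $j$, so part (a) of that lemma gives $e^{W(x+z)/2}-e^{W(x)/2}\le C_2$. The opposite bound follows by using the step $-z$ from the point $x+z$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $y\in\Lambda^c$ be closest to $x$. In at most $|x-y|$ steps we can pass from $x$ to a point $x'$ with $|x'-y|\le dp$. There $v(x')\le(dpM)^2$. By \eqref{Wv} and \eqref{lipschitz},
\[
e^{\lambda_0^2v(x)/4}\le e^{W(x)/2}\le C\big(1+\dist(x,\Lambda^c)\big).
\]
This proves \eqref{varbound}. Next, \eqref{harnack} gives
\[
\mu_\Lambda^b\big(e^{\lambda(h(x)-m(x))}\big)\le e^{3\lambda^2v(x)/4},\qquad|\lambda|\le\lambda_0 .
\]
Markov's inequality with $|\lambda|=t/(2v(x)+t/\lambda_0)$ bounds the probability in \eqref{tail} by $2e^{-|\lambda|t/2}$. Together with \eqref{varbound} this proves \eqref{tail}.\qed

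\medskip
The same estimates show that local statistics are almost constant over distances exponentially large in the variance.

\begin{Cor}\label{slow}
There are positive $C,c$, depending only on $M$ and $p$, such that for all $x\in\bbZ^d$, all $y\in x+p\bbZ^d$ and all $r$-local $F$,
\[
\big|\mu_\Lambda^b(F\circ\tau_y)-\mu_\Lambda^b(F\circ\tau_x)\big|\le C\,2^r\|F\|\,|x-y|\,e^{-c\,v(x)} .
\]
\end{Cor}
\begin{proof}
By \eqref{Wv} it suffices to prove the bound with $e^{-W(x)/2}$ in place of $e^{-cv(x)}$. That bound is trivial if $2C_2|x-y|\ge e^{W(x)/2}$. Otherwise, by \eqref{lipschitz}, we have $e^{-\kappa v}\le e^{-W}\le4e^{-W(x)}$ along a shortest sequence of steps from $x$ to $y$. Sum \eqref{shiftbound} with $\lambda=0$ along this sequence.
\end{proof}

\section{Tilted states}\label{sec_states}

From now on $d=2$ and $p=1$.

\subsection{Gradient Gibbs measures}\label{sub_states}
A gradient Gibbs measure is a law $\nu$ on admissible functions modulo constants whose conditional law in each box $\Delta_N=\{-N,\dots,N\}^2$, given the configuration outside, is $\mu_{\Delta_N}^h$. We use two standard facts \cite{Ge,Sh}. First, $\nu$ is extremal if and only if it is tail trivial, and in that case $\mu_{\Delta_N}^h\to\nu$ locally for $\nu$-almost every $h$. In particular, \eqref{finitecov} holds for extremal $\nu$. Second, the ergodic components of a translation invariant gradient Gibbs measure are again gradient Gibbs measures.

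We also need the following theorem of Sheffield \cite[Chapters 6, 8 and 9]{Sh}.

\smallskip
\noindent\emph{For each $u\in U$ there is exactly one ergodic gradient Gibbs measure $\mu_u$ with mean gradient $u$. It is extremal. If $u\notin\bbZ^2$, it is not the gradient of a Gibbs measure on heights.}
\smallskip

Put $v_N(h)=v_{\Delta_N}^h(0)$ and $\bar v_N=\nu(v_N)$. The sequence $\bar v_N$ is non-decreasing. We call $\nu$ \emph{rough} if it is unbounded.

\begin{Le}\label{rough}
If $\nu$ is not rough, it is the gradient of a Gibbs measure on heights. If $\nu$ is rough and extremal, then $v_N\to\infty$ almost surely.
\end{Le}
\begin{proof}
The variables $Y_N=h(0)-m_{\Delta_N}^h(0)$ are functions of the gradient. They have orthogonal increments, and $\nu(Y_N^2)=\bar v_N$. If $\bar v_N$ is bounded, they converge almost surely along a subsequence. Along it, $a(h)=\lim m_{\Delta_N}^h(0)$ exists. This limit does not depend on the heights in any finite set, and $a(h+1)=a(h)+1$. Hence $h-\lfloor a(h)\rfloor$ is a function of the gradient, and its law is a Gibbs measure on heights.

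For $N\ge j$, the law of total variance gives $v_N(h)\ge\mu_{\Delta_N}^h(v_j)$. If $\nu$ is extremal, the right side tends almost surely to $\bar v_j$. This proves the second claim.
\end{proof}

\subsection{Convergence and classification}
\begin{proof}[Proof of Theorem~\ref{local}]
(i) Since the variance diverges, $\dist(0,\Lambda_N^c)\to\infty$. So every subsequential local limit $\nu$ is a gradient Gibbs measure. By Corollary~\ref{slow} it is translation invariant, and its mean gradient is $u$. It also inherits the inequality \eqref{finitecov}.

Let $Q_i$ be the limit in $L^2(\nu)$ of $(h(je_i)-h(0))/j$ as $j\to\infty$. Its variance is the Ces\`aro limit of the covariances between the increments along $(0,e_i)$ and along $(je_i,(j+1)e_i)$. If this variance were positive, $\Var_\nu(h(je_i)-h(0))$ would tend to infinity. By \eqref{finitecov} those covariances would then tend to zero, which is a contradiction. Hence $Q_i=u_i$ almost surely. Almost every ergodic component of $\nu$ thus has slope $u$, and Sheffield's theorem gives $\nu=\mu_u$.

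(ii) Let $\nu$ be extremal and not the gradient of a Gibbs measure on heights. By Lemma~\ref{rough}, for a typical $h$ we have both $v_N(h)\to\infty$ and $\mu_{\Delta_N}^h\to\nu$. The mean gradient $u$ of $\nu$ at the origin lies in the closure of $U$, and $\nu$ is translation invariant by Corollary~\ref{slow}. If $u_i$ were an extreme increment, all increments in direction $i$ would equal $u_i$ almost surely, and $v_N$ would vanish. So $u\in U$, and (i) gives $\nu=\mu_u$.
\end{proof}

To see that the variance hypothesis in (i) is necessary, suppose that $\dist(0,\Lambda_N^c)\to\infty$ and that $\mu_{\Lambda_N}^{b_N}\to\mu_u$ with $u\notin\bbZ^2$. Then $\liminf_Nv_{\Lambda_N}^{b_N}(0)\ge\mu_u(v_j)$ for every $j$. The right side is unbounded in $j$, by Sheffield's theorem and Lemma~\ref{rough}.

\subsection{Fluctuations in the tilted states}
\begin{proof}[Proof of Theorem~\ref{tilted}]
Since $\mu_u$ is extremal, \eqref{covbound} follows from Proposition~\ref{decay}, with $c=2\kappa$. By translation invariance, the second difference of $G$ at $x$ in direction $e_1$ is twice the covariance of the increments along $(0,e_1)$ and $(x,x+e_1)$. Therefore
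\begin{equation}\label{secondG}
|G(x+e_1)-2G(x)+G(x-e_1)|\le32M^2e^{-2\kappa G(x)} .
\end{equation}
So Lemma~\ref{ode} applies on each horizontal line, with $\gamma=\kappa$. We claim that
\begin{equation}\label{sublinear}
\lim_{j\to\infty}G(je_1)/j=0 .
\end{equation}

Suppose first that $\mu_u$ is not rough. By extremality, the conditional mean of $h(x)-h(0)$ given the outside of $\Delta_N$ tends to a constant in $L^2$. The expected conditional variances of $h(x)$ and of $h(0)$ are at most $\sup_N\bar v_N$. Hence $G\le4\sup_N\bar v_N$, and \eqref{sublinear} holds.

Suppose now that $\mu_u$ is rough. Since $G(x)\ge\bar v_N$ for $x\notin\Delta_N$, we have $G(x)\to\infty$ as $|x|\to\infty$. Given $T>0$, choose $l$ such that $f(j)=G(je_1+le_2)$ is at least $T$ for all $j\in\bbZ$. By Lemma~\ref{ode}(b), $\limsup_jf(j)/j\le C_1e^{-\kappa T}$. On the other hand,
\[
\big|\sqrt{G(je_1)}-\sqrt{f(j)}\big|\le M|l| .
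\]
Letting $T\to\infty$ proves \eqref{sublinear}.

Lemma~\ref{ode}(a) now gives $e^{\kappa G(je_1)}\le1+\kappa C_1j$ for $j\ge0$. The same argument applies in direction $e_2$. Since $G$ is even and $\sqrt G$ is subadditive, \eqref{Gbound} follows.
\end{proof}

\subsection{Some remarks on other models}
\emph{Remark 1.} Property \eqref{cycles} survives if diagonals of unit squares are added to the lattice in a periodic way. The proof of Theorem~\ref{main} then goes through unchanged. The theorem therefore also covers lozenge tilings, Lipschitz functions on the triangular lattice, and the six-vertex model with weights $c\ge\max(a,b)$.

\smallskip
\noindent\emph{Remark 2.} Propositions~\ref{strip} and~\ref{decay} do not use periodicity. They hold for every realization of bond disorder of any kind, as long as the $V_e$ are convex with increments bounded by $M$. Theorem~\ref{main} does need some homogeneity. If the potentials force $h$ to be constant on each of $N$ concentric squares and allow unit jumps between them, the variance at the centre is of order $N$.

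\smallskip
\noindent\emph{Remark 3.} Bounded increments are essential in Lemma~\ref{nested}. Our results say nothing about the untruncated discrete Gaussian and solid-on-solid models. We also give no lower bound on the variance.

\section{Appendix}

The first lemma, and its proof, are due to Tim\'ar \cite{Ti}.

\begin{Le}\label{timar}
Assume \eqref{cycles}, and let $A$ and $\bbV\setminus A$ be connected. Then any two points of $\partial A$ are joined by a sequence in $\partial A$ whose consecutive points are at distance at most $2$.
\end{Le}
\begin{proof}
Otherwise the boundary bonds split into two non-empty classes whose sets of endpoints are at distance greater than $2$. Pick one bond from each class, and complete them to a cycle by a path in $A$ and a path in $\bbV\setminus A$. This cycle contains exactly one bond of the first class. By \eqref{cycles}, some closed walk of length at most $4$ uses bonds of the first class an odd number of times. A closed walk uses boundary bonds an even number of times, so this walk also uses a bond of the second class. But all its vertices are within distance $2$ of each other.
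\end{proof}

\begin{Le}\label{ode}
Let $f:\bbZ\to[0,\infty)$ satisfy
\[
|f(j+1)-2f(j)+f(j-1)|\le C_0e^{-2\gamma f(j)},\qquad j\in\bbZ,
\]
where $C_0,\gamma>0$. Put $C_1=\max\{4C_0,\,2\sqrt{C_0/\gamma}\}$.
\begin{enumerate}
\item[(a)] If $\liminf_{j\to+\infty}f(j)/j=0$, then $e^{\gamma f(j+1)}-e^{\gamma f(j)}\le\gamma C_1$ for all $j$.
\item[(b)] If $f\ge T\ge0$ and $f(j)\to\infty$ as $j\to-\infty$, then $f(j+1)-f(j)\le C_1e^{-\gamma T}$ for all $j$.
\end{enumerate}
\end{Le}
\begin{proof}
Write $\delta_j=f(j+1)-f(j)$. Let $T\ge0$ and $q=C_1e^{-\gamma T}$. Suppose that $i<l$, that $f(i+1)\ge T$, and that $\delta_j\ge q/2$ for $i<j<l$. Then $f(j)\ge T+(j-i-1)q/2$ for $i<j\le l$. Summing the second differences, we get
\begin{equation}\label{escape}
|\delta_l-\delta_i|\le C_0e^{-2\gamma T}\sum_{j\ge0}e^{-\gamma qj}\le C_0e^{-2\gamma T}\Big(1+\frac1{\gamma q}\Big)\le\frac q2 .
\end{equation}

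(a) Fix $i$ and take $T=f(i+1)$. If $\delta_i\ge q$, then \eqref{escape} and induction give $\delta_l\ge q/2$ for all $l>i$. This contradicts the hypothesis. Hence $\delta_i<C_1e^{-\gamma f(i+1)}$, and by convexity
\[
e^{\gamma f(i+1)}-e^{\gamma f(i)}\le\gamma\,\delta_i\,e^{\gamma f(i+1)}\le\gamma C_1 .
\]

(b) Suppose that $\delta_l>q$. Since $f(j)\to\infty$ as $j\to-\infty$, there is a largest $i<l$ with $\delta_i\le q/2$. Then \eqref{escape} gives $\delta_l\le q$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023).
\bibitem{AW} S. Armstrong and W. Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez, The Discrete Gaussian model, I and II, \emph{Ann. Probab.} 52 (2024).
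\bibitem{CI} P. Caputo and D. Ioffe, Finite volume approximation of the effective diffusion matrix: the case of independent bond disorder, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).
\bibitem{CPST} N. Chandgotia, R. Peled, S. Sheffield and M. Tassy, Delocalization of uniform graph homomorphisms from $\bbZ^2$ to $\bbZ$, \emph{Comm. Math. Phys.} 387 (2021).
\bibitem{CP} O. Cohen-Alloro and R. Peled, Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms, \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem{CEP} H. Cohn, N. Elkies and J. Propp, Local statistics for random domino tilings of the Aztec diamond, \emph{Duke Math. J.} 85 (1996).
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi and G. Ray, Logarithmic variance for the height function of square-ice, \emph{Comm. Math. Phys.} 396 (2022).
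\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.
\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.
\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).
\bibitem{GMT} A. Giuliani, V. Mastropietro and F. Toninelli, Non-integrable dimers: universal fluctuations of tilted height profiles, \emph{Comm. Math. Phys.} 377 (2020).
\bibitem{GM} A. Glazman and I. Manolescu, Uniform Lipschitz functions on the triangular lattice have logarithmic variations, \emph{Comm. Math. Phys.} 381 (2021).
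\bibitem{Hu} J. Huang, Edge statistics for lozenge tilings of polygons, I: concentration of height function on strip domains, \emph{Probab. Theory Related Fields} 188 (2024).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{LL} B. Laslier and E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.
\bibitem{MS} M. Michelen and J. Sahasrabudhe, Central limit theorems and the geometry of polynomials, arXiv:1908.09020.
\bibitem{Sh} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\end{thebibliography}

\end{document}
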